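\documentclass[11pt]{article}
\usepackage{amssymb, amsfonts, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bE}{\mathbb E}
\newcommand{\bK}{\mathbb K}
\newcommand{\bR}{\mathbb R}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fH}{\mathfrak H}
\newcommand{\tM}{\widetilde M}
\newcommand{\eps}{\varepsilon}
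\newcommand{\pvac}{P_{\Omega}}
\newcommand{\wn}[1]{\| #1 \|_{1,\infty}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\begin{center}
{\bf\Large Singular spectrum in free products, and the regularity of}

\vspace{6pt}

{\bf\Large multi-variable free additive convolution}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\cA$ and $\cB$ be arbitrary free $*$-subalgebras of a tracial
$W^*$-probability space. We prove that the singular part of every
selfadjoint matrix over the algebra generated by $\cA$ and $\cB$ is
equivalent to a direct summand of $T_{\cA}\oplus T_{\cB}$, where
$T_{\cA}$ is a matrix over $\cA$ and $T_{\cB}$ is a matrix over $\cB$.
In particular, absence of singular continuous spectrum passes to free
products. We show that positivity of Novikov--Shubin invariants and
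the determinant class property pass to free products as well.

As an application we extend Belinschi's theorem on the Lebesgue
decomposition of $\mu\boxplus\nu$ to joint distributions. If $\mu,\nu$
are tracial distributions of bounded $k$-tuples with invertible
covariance matrices, then under $\mu\boxplus\nu$ every selfadjoint
matrix polynomial has finitely many atoms, no singular continuous part,
and a density bounded by a rational function.
\end{abstract}

\section{Introduction and statements of results}

Most of what is known about the regularity of free additive convolution
comes from subordination (\cite{V93}, \cite{Bi98}, \cite{V00}). Let
$\mu,\nu$ be compactly supported probability measures on $\bR$, neither
of them a point mass. Then $\mu\boxplus\nu$ has finitely many atoms
\cite{BV98} and no singular continuous part \cite{B08}. Its density is
bounded if $\mu(\{s\})+\nu(\{t\})<1$ for all $s,t$ \cite{B14}.

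Nica \cite{N09} extended subordination to the space $\cD_c(k)$ of joint
distributions of $k$-tuples of bounded selfadjoint variables, and gave
an operator model for it. The purpose of this paper is to extend the
regularity theorem to the tracial distributions in $\cD_c(k)$. We do
this by answering a more general question: where does the singular
spectrum of an element of a free product come from?

Throughout the paper $M$ is a von Neumann algebra with a faithful normal
tracial state $\tau$, and $\cA,\cB\subseteq M$ are unital
$*$-subalgebras which are free with respect to $\tau$. Nothing else is
assumed about them. We write $\cP$ for the algebra generated by
$\cA\cup\cB$; no closure is taken. For a matrix $x$ over $M$, we denote
by $\bE(x)$ the scalar matrix obtained by applying $\tau$ to the
entries. We put $\Tr=\tr\circ\,\bE$, where $\tr$ is the unnormalized
trace, and $\|x\|_2^2=\Tr(x^*x)$.

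\begin{definition}\label{def:smooth}
Let $T\in M_n(M)$ be selfadjoint, with spectral projections $E_T(I)$.

$1^o$ The {\em spectral measure} of $T$ is $\sigma_T=\Tr\circ E_T$. The
{\em singular projection} of $T$ is $E_T(I)$, where $I$ is a Lebesgue
null set which carries the singular part $\sigma_T^{\,s}$ of $\sigma_T$.

$2^o$ A matrix $K$ over $M$ with $n$ columns is {\em $T$-smooth} if there
is a constant $c$ such that $\|K E_T(I)\|_2^2\le c\,|I|$ for every Borel
set $I\subseteq\bR$. Here $|I|$ is the Lebesgue measure of $I$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $T\in M_n(\cP)$ be selfadjoint. There exist a selfadjoint matrix
$T_{\cA}$ over $\cA$ and a selfadjoint matrix $T_{\cB}$ over $\cB$ such
that $T_0=T_{\cA}\oplus T_{\cB}$ has the following properties.

$1^o$ There are rectangular matrices $U,C$ over $\cP$ and a non-zero
polynomial $f$ such that
\begin{equation}\label{eq:main}
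UC=f(T),\qquad T_0C-CT \ \mbox{ is $T$-smooth.}
\end{equation}

$2^o$ There is a partial isometry $V$ with entries in $M$ such that
$V^*V$ is the singular projection of $T$ and $VT=T_0V$. In particular
\[
\sigma_T^{\,s}\le\sigma_{T_{\cA}}^{\,s}+\sigma_{T_{\cB}}^{\,s}.
\]
\end{theorem}

It is essential here that $T_{\cA},T_{\cB}$ are finite matrices over
$\cA,\cB$ themselves, and not over their closures. This is what allows
one to transfer spectral properties from the factors to the free
product.

\begin{theorem}\label{thm:perm}
Consider the following properties of a selfadjoint matrix $T$.
\begin{itemize}
\item[(a)] $\sigma_T$ has no singular continuous part.
\item[(b)] $\sigma_T$ has finitely many atoms.
\item[(c)] There is $\alpha>0$ such that
$\sigma_T(\{0<|t|<\eps\})=O(\eps^{\alpha})$.
\item[(d)] $\int_{0<|t|<1}\log(1/|t|)\,d\sigma_T(t)<\infty$.
\item[(e)] $\sigma_T$ has finitely many atoms, and its non-atomic part
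has a H\"older continuous distribution function.
\end{itemize}
If one of these properties holds for all selfadjoint matrices over $\cA$
and over $\cB$, then it holds for all selfadjoint matrices over $\cP$.
\end{theorem}

\begin{remark}
$1^o$ By induction, Theorem \ref{thm:main}.2 and Theorem \ref{thm:perm}
extend to any number of free subalgebras.

$2^o$ For $\cA=\bC G$ and $\cB=\bC H$ one has $\cP=\bC[G*H]$. So each of
(a)--(e) defines a class of groups which is closed under free products.
Property (c) is positivity of the Novikov--Shubin invariant (cf.\ the
conjecture of Lott and L\"uck \cite{LL95}), and (d) is the determinant
class condition. Properties (a), (b), (c) can all fail for wreath
products; see \cite{GZ01}, \cite{G15} and the discussion in \cite{Bo26}.
The groups $\mathbb Z^d$ have (a) and (b) by Floquet theory, and have
(c) by \cite{Lu15}. Hence all free products of such groups, for instance
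$\mathbb Z^2*\mathbb Z$, have (a)--(d).
\end{remark}

We now return to $\boxplus$. Call $\mu\in\cD_c(k)$ {\em non-degenerate}
if its covariance matrix $[\,\mu(X_iX_j)-\mu(X_i)\mu(X_j)\,]_{i,j}$ is
invertible. For $k=1$ this says that $\mu$ is not a point mass. In the
next theorem the factors may have any singular spectrum whatsoever; it
turns out that polynomials in the sum inherit at most finitely many
eigenvalues from it.

\begin{theorem}\label{thm:conv}
Let $\mu,\nu\in\cD_c(k)$ be tracial and non-degenerate. Let $Q$ be a
selfadjoint matrix over $\bC\langle X_1,\ldots,X_k\rangle$, and let
$\sigma$ be the distribution of $Q$ under $\mu\boxplus\nu$. Then there is
a non-zero polynomial $f$ such that
\[
|f(t)|^2\,d\sigma(t)\le dt .
\]
Thus $\sigma$ is the sum of finitely many atoms and of an absolutely
continuous measure with density at most $1/|f|^2$.
\end{theorem}

\begin{remark}
Non-degeneracy cannot be omitted: if $\nu(X_1^2)=0$, then $X_1$ has the
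same distribution under $\mu\boxplus\nu$ as under $\mu$. Our proofs use
the trace, and we make no claim about non-tracial distributions. Nor do
we address the analyticity of the density, which in one variable is
part of \cite{B08}.
\end{remark}

\begin{remark}
{\em (Earlier work.)}
The distribution of a polynomial in free variables can be computed by
operator-valued subordination \cite{BMS17}. Its atoms were studied in
\cite{SS15}, \cite{BBL19} and \cite{ACSY21}. When the variables have
algebraic Cauchy transforms, so does the polynomial (\cite{SS15},
\cite{A14}; see \cite{S03} for free groups), and this rules out singular
continuous spectrum. Related results for certain convolution operators
on free products of groups appear in \cite{BLS26}. Under hypotheses of
a different kind, Charlesworth and Shlyakhtenko \cite{CS16} proved
absolute continuity for multi-homogeneous polynomials in variables
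having a dual system, and Banna and Mai \cite{BM20} proved H\"older
continuity under finite free Fisher information. The theorems above
require neither algebraicity nor regularity, and they allow the two
factors to be arbitrary noncommutative algebras. In spirit, Theorem
\ref{thm:main} is a spectral counterpart of the Kurosh-type theorems of
\cite{IPP08}, which are not used here.
\end{remark}

\begin{remark}
{\em (Method.)}
We start from the projection onto the $s$-free product space of
\cite{L07}, which carries the operator model for subordination in
Remark 4.11 of \cite{N09}. Its commutators with $\cP$ have finite rank
and are described by Voiculescu's liberation derivation \cite{V99}.
Finite rank commutators were used against singular spectrum in
\cite{CS16}. A linearization of the kind used in \cite{HT05},
\cite{BMS17} turns the resolvent of $T$ into an idempotent $\Pi(z)$. The
main analytic step is that $\Pi(z)$ obeys a universal weak-$L^1$ bound
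after conjugation by a suitable scalar matrix. We have no control on
this matrix, so the bound is only useful for quantities that are
invariant under conjugation. An algebraic argument over $\bC(z)$ shows
that these quantities account for everything except a contribution from
the two factors. Rescaling by scalar matrices and reduction to stable
blocks are familiar from operator scaling; see \cite{MS24} for their use
with semicircular variables. Lemma \ref{lem:powers} is a matrix version
of an argument of Powers \cite{P75}.
\end{remark}

\begin{remark}
{\em (Organization of the paper.)}
Section 2 collects background and sets up the linearization. Section 3
proves the weak-$L^1$ bound, and Section 4 proves a lower bound in the
same quasi-norm. The two are combined in Section 5. Theorems
\ref{thm:main} and \ref{thm:conv} are proved in Section 6, and Theorem
\ref{thm:perm} in Section 7.
\end{remark}

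\section{Background and notations}

\begin{center}{\bf 2A. Ranks and distribution functions}\end{center}

\begin{notation}
For a rectangular matrix $x$ over $M$ and $\lambda\ge0$ we put
\[
d_x(\lambda)=\Tr 1_{(\lambda,\infty)}(|x|),\qquad \rk x=d_x(0),\qquad
\wn{x}=\sup_{\lambda>0}\lambda\, d_x(\lambda).
\]
One has $d_{x+y}(\lambda+\lambda')\le d_x(\lambda)+d_y(\lambda')$, and
\[
\wn{x+y}\le2\wn{x}+2\wn{y},\qquad \wn{axb}\le\|a\|\,\wn{x}\,\|b\|
\]
(see \cite{FK86}). The rank is subadditive, and $\rk(xy)\le n$ if $x$ has
$n$ columns.
\end{notation}

\begin{remark}\label{rem:lsc}
If $\wn{x_j-x}\to0$, and in particular if $x_j\to x$ in norm, then
$\rk x\le\liminf\rk x_j$. Indeed,
$d_x(\lambda)\le\rk x_j+\wn{x-x_j}/\lambda$ for all $\lambda>0$. By
compactness of the unit sphere, the ranks of the non-zero elements of a
finite-dimensional subspace of $M$ are therefore bounded away from $0$.
\end{remark}

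\begin{center}{\bf 2B. Reduced words}\end{center}

\begin{notation}
Let $A,B$ be the weak closures of $\cA,\cB$. We may and do assume that
they generate $M$. The trace-preserving conditional expectations onto
$A$ and $B$ are denoted by $\bE_A$ and $\bE_B$, and are applied to
matrices entrywise. A {\em reduced word} is an alternating product of
elements of trace zero from $A$ and $B$. We use the standard
identification of $L^2(M)$ with the free product Hilbert space, under
which reduced words become elementary tensors \cite{VDN92}. It shows in
particular that $\cP$ is the algebraic free product of $\cA$ and $\cB$.

Let $\pvac$ be the projection of $L^2(M)$ onto $\bC1$. Let $\cL$ be the
closed span of $1$ and of the reduced words whose last letter is in $A$,
and let $R$ be the projection onto $\cL$. The space $\cL$ is invariant
under left multiplication by $A$, and $\cL\ominus\bC1$ is invariant under
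left multiplication by $B$. Hence
\begin{equation}\label{eq:R}
[R,a]=0,\qquad [R,b]=[\pvac,b]\qquad(a\in A,\ b\in B).
\end{equation}
Also $\bE_AR=\bE_A$ and $\bE_BR=\pvac$ on $L^2(M)$. For a matrix $x$ we
write $R(x)$ for the result of applying $R$ to its entries, while $Rx$
stands for a product of operators.
\end{notation}

\begin{notation}
View $\cP\otimes\cP$ as a bimodule via $x(y\otimes y')x'=xy\otimes y'x'$.
Let $\delta:\cP\to\cP\otimes\cP$ be the derivation with
\[
\delta(a)=0,\qquad\delta(b)=1\otimes b-b\otimes1\qquad(a\in\cA,\ b\in\cB).
\]
We apply $\delta$ to matrices entrywise. For matrices $x,y$ of matching
sizes, $x\otimes y$ denotes the matrix with entries
$\sum_jx_{ij}\otimes y_{jl}$. By (\ref{eq:R}), if
$\delta(T)=x\otimes y$ then $[R,T]=x\pvac y$.
\end{notation}

\begin{center}{\bf 2C. Linearization}\end{center}

\begin{definition}
An idempotent $\Pi\in M_m(M)$ is {\em split} if $\Pi=L^{-1}\chi L$, where
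$\chi\in M_m(\bC)$ is a diagonal projection, $L\in M_m(M)$ is invertible,
$(1-\chi)L$ has entries in $A$, and $\chi L$ has entries in $B$.
\end{definition}

If $\Pi$ is split and $S\in GL_m(\bC)$, then $S\Pi S^{-1}$ is split, as
one sees on replacing $L$ by $LS^{-1}$.

\begin{lemma}\label{lem:lin}
Let $T\in M_n(\cP)$ be selfadjoint. There exist $m\ge n$, matrices
$w\in M_{n\times m}(\cP)$, $N\in M_m(\cP)$, $J\in M_m(\bC)$, a diagonal
projection $\chi\in M_m(\bC)$, and matrices $L(z)\in M_m(\cP)$,
$z\in\bC$, with the following properties.

$1^o$ $(1-\chi)L(z)$ has entries in $\cA$, and $\chi L(z)$ has entries in
$\cB$. Up to left and right multiplication by invertible matrices over
$\cP$, the matrix $L(z)$ equals $(T-z)\oplus1_{m-n}$.

$2^o$ $\delta(T)=wJ\otimes w^*$.

$3^o$ For $z$ outside the spectrum of $T$, the split idempotent
$\Pi(z)=L(z)^{-1}\chi L(z)$ is given by
\begin{equation}\label{eq:Pi}
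\Pi(z)=N-F(z)J,\qquad\mbox{where } F(z)=w^*(T-z)^{-1}w.
\end{equation}
\end{lemma}

\begin{proof}
Consider lists of rows $y_1,\ldots,y_m\in M_{1\times n}(\cP)$ in which
$y_1,\ldots,y_n$ is the standard basis and, for $j>n$, one has
$y_j=c_jy_{i(j)}$ with $i(j)<j$ and $c_j\in\cA\cup\cB$. Such a list can be
prolonged until its linear span contains any given finite set of rows.
Choose a list such that $T=\Lambda w^*$, where $w^*$ is the matrix with
rows $y_j$ and $\Lambda\in M_{n\times m}(\bC)$.

Let $L_0\in M_m(\cP)$ have diagonal entries $1$, the entry $-c_j$ in
position $(j,i(j))$ for $j>n$, and zeros elsewhere. It is invertible over
$\cP$, and $L_0w^*=\iota$, where $\iota$ consists of the first $n$ columns
of $1_m$. Let $\chi$ select the indices $j>n$ with $c_j\notin\cA$. Put
$N=L_0^{-1}\chi L_0$ and $v=\Lambda N$. We have $\chi\iota=0$ and
$\delta(L_0)=\chi\otimes L_0-\chi L_0\otimes1$. Applying $\delta$ to
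$L_0w^*=\iota$ thus gives $\delta(w^*)=N\otimes w^*$, and so
$\delta(T)=v\otimes w^*$.

Prolonging the list, with $\Lambda$ replaced by $(\Lambda,0)$, only adds
zero columns to $v$, because $N$ is lower triangular. So we can arrange
that the columns of $v$ are linear combinations of those of $w$, that is,
$v=wJ$. This gives $2^o$.

Let $L(z)$ be obtained from $L_0$ by replacing its first $n$ rows by
$\Lambda-z\iota^*$. Then $L(z)w^*=\iota(T-z)$ and
\[
L(z)L_0^{-1}=\begin{pmatrix}T-z&*\\0&1\end{pmatrix},
\]
which gives $1^o$. Finally $\iota^*N=\iota^*L_0N=\iota^*\chi L_0=0$, so
$L(z)N=\chi L_0+\iota v$. Hence
$L(z)\bigl(N-w^*(T-z)^{-1}v\bigr)=\chi L_0=\chi L(z)$, which is $3^o$.
\end{proof}

\section{A universal upper bound, via subordination}

The goal of this section is the following estimate. Note that the bound
depends on nothing but the size of the matrix.

\begin{proposition}\label{prop:bal}
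Let $\Pi\in M_m(M)$ be a split idempotent. There is $S\in GL_m(\bC)$ such
that $S\,\bE(\Pi)S^{-1}$ is an orthogonal projection and
$\wn{S\Pi S^{-1}}\le10m$.
\end{proposition}

\begin{proof}
{\em Step 1: subordination.} Write $\Pi=L^{-1}\chi L$ and $\pi=\bE(\Pi)$.
By (\ref{eq:R}) we have $[R,L]=\chi[\pvac,L]$ on $L^2(M)^m$, that is,
$(R-\chi\pvac)L=L(R-\Pi\pvac)$. Since $R-\chi\pvac$ commutes with $\chi$,
the operator $R-\Pi\pvac$ commutes with $\Pi$. So
\[
R\Pi-\Pi R=\Pi\pvac(\Pi-1).
\]
Applying this identity and its adjoint to vectors in $\bC^m$, we get
\begin{equation}\label{eq:sub}
R(\Pi)=\Pi\pi,\qquad R(\Pi^*)=\Pi^*(1-\pi^*)+\pi^*.
\end{equation}
Applying $\bE$ shows that $\pi^2=\pi$. After a conjugation we may assume
that $\pi$ is an orthogonal projection. Put
\[
a=\bE_A(\Pi)-\pi,\qquad b=\pi-\bE_B(\Pi),\qquad x=a+b .
\]
The entries of $a$ and $b$ have trace zero. Applying $\bE_A$ and $\bE_B$
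to (\ref{eq:sub}) gives
\begin{equation}\label{eq:ab}
a=(1-\pi)a\pi,\qquad b=\pi b(1-\pi).
\end{equation}
From $(1-\chi)L\Pi=0$ we get $(1-\chi)L\,\bE_A(\Pi)=0$, which says that
$\Pi(\pi+a)=\pi+a$. Likewise $\chi L(1-\Pi)=0$ gives $\Pi(1-\pi+b)=0$.
Adding these, $\Pi(1+x)=\pi+a$. Equivalently,
\begin{equation}\label{eq:y0}
y_0(1+x)=1-2\pi,\qquad\mbox{where } y_0=1-\pi-\Pi .
\end{equation}
The matrix $1-2\pi$ is unitary and $M_m(M)$ is finite, so $1+x$ is
invertible and
\begin{equation}\label{eq:inv}
\Pi=1-\pi-(1-2\pi)(1+x)^{-1}.
\end{equation}

{\em Step 2: the choice of $S$.} Call $y\in M_m(M)$ {\em adapted} if $y\pi$
has entries in $\cL$ and $y(1-\pi)$ has entries in $\bC1\oplus\cL^{\perp}$.
For such $y$, the products in $yx=y(1-\pi)a+y\pi b$ are concatenations of
reduced words. The first summand consists of words ending in $A$, and the
second of words ending in $B$. Hence $yx$ is adapted, $\bE(yx)=0$, and
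\begin{equation}\label{eq:gram}
\bE\bigl((yx)^*yx\bigr)=\bE\bigl(a^*\bE(y^*y)a\bigr)+\bE\bigl(b^*\bE(y^*y)b\bigr)
=\bE\bigl(x^*\bE(y^*y)x\bigr).
\end{equation}
The matrix $y_0$ is adapted by (\ref{eq:sub}), and $y_0=(1-2\pi)-y_0x$ by
(\ref{eq:y0}). So $\Gamma=\bE(y_0^*y_0)$ satisfies
\[
\Gamma=1+\bE(x^*\Gamma x).
\]
By (\ref{eq:ab}) and (\ref{eq:gram}), $\Gamma$ commutes with $\pi$.
Conjugating $\Pi$ by $\Gamma^{1/2}$ leaves $\pi$ unchanged and replaces $x$
by $\Gamma^{1/2}x\Gamma^{-1/2}$. We may therefore assume that
$\bE(x^*x)\le1$.

{\em Step 3: the estimate.} The powers $x^j$ are adapted, and
(\ref{eq:gram}) gives $\bE((x^j)^*x^j)\le1$ by induction. The entries of
$x^j$ are combinations of reduced words of length $j$, so different powers
are orthogonal. For $0<\eps<1$ and $r=1-\eps$, the series
$s=\sum_{j\ge0}(-rx)^j$ thus converges in $L^2$, with
\[
\|s\|_2^2\le m/\eps,\qquad s(1+rx)=1 .
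\]
Let $e=1_{[0,\eps]}(|1+x|)$. Since $1+rx=\eps+r(1+x)$, we have
$\|(1+rx)e\|\le2\eps$, and
\[
\Tr e=\|s(1+rx)e\|_2^2\le4m\eps .
\]
It follows that $\wn{(1+x)^{-1}}\le4m$, and (\ref{eq:inv}) gives
$\wn{\Pi}\le10m$.
\end{proof}

\begin{remark}
Step 1 shows that $\bE_A(\Pi)$ is an idempotent with the same range as
$\Pi$, whose kernel is that of the scalar matrix $\pi$. This is a
projective form of the subordination identity
$\bE_A\bigl((z-X-Y)^{-1}\bigr)=(\omega(z)-X)^{-1}$ of \cite{Bi98},
\cite{V00}. The idea of deriving such identities from a derivation is
Voiculescu's \cite{V00}.
\end{remark}

\section{A lower bound, via rational interpolation}

\begin{notation}
In Sections 4--6 we fix a selfadjoint $T\in M_n(\cP)$ and a number
$\varrho>\|T\|$. We put
\[
\bD=\{z\in\bC\setminus\bR: |z|<\varrho\},\qquad\bK=\bC(z).
\]
The resolvent set of $T$ is connected, and the $M$-valued meromorphic
functions on it form a vector space over $\bK$.
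\end{notation}

The next proposition says that, for compressions of the resolvent, linear
independence over $\bK$ persists quantitatively up to the real axis. The
proof uses the classical factorization of Loewner matrices.

\begin{proposition}\label{prop:indep}
Let $F_l(z)=u_l^*(T-z)^{-1}v_l+b_l$ for $1\le l\le \ell$, where $u_l,v_l$
are columns over $M$ and $b_l\in M$. Suppose that $F_1,\ldots,F_\ell$ are
linearly independent over $\bK$. Then there is a non-zero polynomial $f$
such that
\[
\Bigl\|\sum_lc_lF_l(z)\Bigr\|_{1,\infty}\ge|f(z)|\,|c|,
\qquad z\in\bD,\ c\in\bC^\ell .
\]
\end{proposition}

\begin{proof}
Let $\kappa(z)$ be the infimum of the left-hand side over unit vectors $c$.
For distinct $z_1,\ldots,z_d\in\bD$ put
\[
\kappa_d(z_1,\ldots,z_d)=\sum_{i=1}^d\kappa(z_i)\prod_{j\ne i}|z_i-z_j|^{-1}.
\]
It suffices to show that $\inf\kappa_d>0$ for some $d$. Indeed, take the
least such $d$, and let $\eps=\inf\kappa_d$. If $d=1$, take $f=\eps$.
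Otherwise there is a sequence of $(d-1)$-tuples along which
$\kappa_{d-1}\to0$, and we may assume that it converges to some
$(t_1,\ldots,t_{d-1})$. Adjoining to these tuples a fixed
$z\in\bD\setminus\{t_1,\ldots,t_{d-1}\}$ and passing to the limit gives
$\kappa(z)\ge\eps\prod_j|z-t_j|$, as required.

Let $\Sigma$ be a compact segment in the upper half-plane, disjoint from
$\overline{\bD}$. It is uncountable, so by Remark \ref{rem:lsc} there are an
integer $r\ge1$ and an infinite set $\Sigma_0\subseteq\Sigma$ with the
following property: for $\zeta\in\Sigma_0$, every non-zero linear combination
of $F_1(\zeta),\ldots,F_\ell(\zeta)$ has rank greater than $n\ell/r$. We
claim that $\inf\kappa_d>0$ for $d=\ell r$.

Suppose not. Then there is a sequence of tuples $(z_1,\ldots,z_d)$, with unit
vectors $c^{(1)},\ldots,c^{(d)}\in\bC^\ell$, along which
\begin{equation}\label{eq:small}
\sum_i\Bigl\|\sum_lc^{(i)}_lF_l(z_i)\Bigr\|_{1,\infty}
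\prod_{j\ne i}|z_i-z_j|^{-1}\longrightarrow0 .
\end{equation}
(We suppress the index of the sequence.) For each tuple choose
$c\in\bC[z]^\ell$ of degree at most $d-r$, with coefficient vector of norm
$1$, such that $c(z_i)\in\bC c^{(i)}$ for all $i$. This is possible because
there are $(\ell-1)d$ linear conditions on $\ell(d-r+1)=(\ell-1)d+\ell$
unknowns. Put $G=\sum_lc_lF_l$.

Pass to a subsequence along which the $z_i$ and the polynomials $c$ converge.
The limit $G_\infty$ of $G$ is not identically zero, by independence over
$\bK$. So it has finitely many zeros on $\Sigma$, and we can fix distinct
$\zeta_1,\ldots,\zeta_r\in\Sigma_0$ at which it does not vanish.

Let $g_1,\ldots,g_r$ be the polynomials of degree at most $r-1$ with
$g_a(\zeta_b)=\delta_{ab}$, and let
$q(t)=\prod_i(t-z_i)\prod_a(t-\zeta_a)$. Consider the $r\times r$ matrix $Y$
over $M$ with entries
\[
Y_{ab}=\sum_{\omega:\,q(\omega)=0}\frac{g_a(\omega)g_b(\omega)}{q'(\omega)}\,G(\omega).
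\]
For a polynomial $h$ of degree at most $\deg q-2$ one has
\[
\sum_\omega\frac{h(\omega)}{q'(\omega)}=0,\qquad
\sum_\omega\frac{h(\omega)}{q'(\omega)(t-\omega)}=\frac{h(t)}{q(t)} .
\]
This applies to $h=g_ac_lg_b$, whose degree is at most $d+r-2$, and gives
\[
Y_{ab}=\sum_l\bigl(u_l^*g_a(T)\bigr)\,c_l(T)q(T)^{-1}\,\bigl(g_b(T)v_l\bigr).
\]
Hence $\rk Y\le n\ell$. On the other hand, the contribution to $Y$ of the
points $\omega=z_i$ tends to $0$ in $\wn{\cdot}$, by (\ref{eq:small}). The
contribution of the points $\omega=\zeta_a$ converges in norm to a diagonal
matrix whose entries are non-zero multiples of the $G_\infty(\zeta_a)$. That
matrix has rank greater than $n\ell$, which contradicts Remark \ref{rem:lsc}.
\end{proof}

\section{The construction of smooth matrices}

In this section we show that, after multiplication by a polynomial in $T$,
the tensor $\delta(T)$ is the sum of a commutator and of a $T$-smooth term.
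We use the objects $w,N,J,F,\Pi$ of Lemma \ref{lem:lin}, and write
$w_1,\ldots,w_m$ for the columns of $w$. Note that $T$-smoothness is
preserved by sums, by left multiplication with matrices over $M$, and by
right multiplication with polynomials in $T$.

\begin{notation}
$1^o$ For a matrix-valued function $\phi$ put $\phi^*(z)=\phi(\bar z)^*$.
Evaluation at real points shows that $u^*u\ne0$ for every non-zero column
$u\in\bK^m$. So every subspace of $\bK^m$ is the range of a unique
selfadjoint idempotent in $M_m(\bK)$.

$2^o$ Let $\bK\cP$ be the $\bK$-span of the constant functions with values in
$\cP$. Among the entries of $F$ choose a maximal family $(\rho_\alpha)$ which
is linearly independent over $\bK$ modulo $\bK\cP$. Then
\begin{equation}\label{eq:F}
F\equiv\sum_\alpha H_\alpha\rho_\alpha\quad\mbox{modulo }M_m(\bK\cP),
\end{equation}
with uniquely determined $H_\alpha\in M_m(\bK)$. Let $\fH$ be the $\bK$-span
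of the $H_\alpha$. We have $F^*=F$, and each $\rho_\alpha^*$ is again an entry
of $F$. Comparing (\ref{eq:F}) with its adjoint thus gives
$\fH\subseteq\fH^*$, hence $\fH=\fH^*$.

$3^o$ Let $V_0=\bigcap_\alpha\ker H_\alpha\subseteq\bK^m$, and let $O$ be the
selfadjoint idempotent with kernel $V_0$. Then $H=OHO$ for all $H\in\fH$. We
put
\[
J_1=OJO,\qquad V_1=J_1\bK^m .
\]

$4^o$ For $u\in\bC[z]^m$ put $\widehat u=\sum_ju_j(T)w_j$, a column over
$\cP$. Then
\begin{equation}\label{eq:hat}
wu(z)=\widehat u+(T-z)Y(z),
\end{equation}
where $Y$ is a polynomial in $z$ whose coefficients are columns over $\cP$.
Hence the measure $\sigma_u(I)=\|E_T(I)\widehat u\|_2^2$ satisfies
\begin{equation}\label{eq:cauchy}
\int\frac{d\sigma_u(t)}{t-z}-u^*(z)\,\bE(F(z))\,u(z)\in\bC[z].
\end{equation}
\end{notation}

\begin{lemma}\label{lem:iso}
For $u\in\bK^m$ the following are equivalent:

(i) $u^*Hu=0$ for all $H\in\fH$;

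(ii) there is a non-zero polynomial $h$ such that $hu\in\bC[z]^m$ and
$\widehat{hu}=0$;

(iii) $u\in V_0$.
\end{lemma}

\begin{proof}
We may assume that $u\in\bC[z]^m$. If (i) holds, then by (\ref{eq:F}) and
(\ref{eq:cauchy}) the Cauchy transform of $\sigma_u$ is rational. So
$\sigma_u$ has finite support, and $\widehat{hu}=h(T)\widehat u=0$ for any $h$
vanishing on it. If (ii) holds, then (\ref{eq:hat}) shows that $Fu$ has
entries in $\bK\cP$, so $H_\alpha u=0$ for all $\alpha$. Clearly (iii)
implies (i).
\end{proof}

\begin{lemma}\label{lem:trace}
One has $J_1^*=-J_1$. For every $u\in V_1$ there is an element $W$ of the
unital $\bK$-algebra generated by the matrices $H_\alpha J$ such that
\begin{equation}\label{eq:trace}
u^*Hu=\tr(WHJ),\qquad H\in\fH .
\end{equation}
\end{lemma}

\begin{proof}
The operator $[R,T]=wJ\pvac w^*$ is skew-adjoint. So $G(J+J^*)G=0$, where
$G=\bE(w^*w)$. If $c\in\bC^m$ and $Gc=0$, then $wc=0$, and so $c\in V_0$.
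Thus the range of $O$ is contained in $G\bK^m$, and $O(J+J^*)O=0$.

It follows that $J_1$ is invertible on $V_1$, and that
$\beta(u,v)=v^*J_1^{-1}u$ is a non-degenerate skew-hermitian form on $V_1$.
For $H\in\fH$ and $u,v\in V_1$ we have
\begin{equation}\label{eq:beta}
\beta(J_1Hu,v)=v^*Hu=-\beta(u,J_1H^*v).
\end{equation}
Let $\fA$ be the unital $\bK$-algebra of operators on $V_1$ generated by the
$J_1H$, $H\in\fH$. Let $V\subseteq V_1$ be an $\fA$-invariant subspace, and let
$V'$ be its $\beta$-orthogonal. By (\ref{eq:beta}), $V'$ is invariant too. If
$u\in V\cap V'$, then $u^*Hu=\beta(J_1Hu,u)=0$ for all $H\in\fH$. By Lemma
\ref{lem:iso} this gives $u\in V_0\cap V_1=\{0\}$. So $V_1=V\oplus V'$, and
$V_1$ is a semisimple $\fA$-module.

The kernel of the bilinear form $(x,y)\mapsto\tr_{V_1}(xy)$ on $\fA$ is an
ideal. Its elements are nilpotent, since $\bK$ has characteristic zero. Such
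an ideal annihilates every semisimple module, so the form is non-degenerate.
Hence for $u\in V_1$ there is $x\in\fA$ such that
$\beta(yu,u)=\tr_{V_1}(xy)$ for all $y\in\fA$. Take $y=J_1H$. Then
(\ref{eq:trace}) follows from (\ref{eq:beta}) and from the identity
\[
\tr_{V_1}(J_1H_{\alpha_1}\cdots J_1H_{\alpha_j}J_1H)
=\tr(H_{\alpha_1}J\cdots H_{\alpha_j}JHJ),\qquad j\ge0 .
\]
The latter holds because the product on the left maps $\bK^m$ into $V_1$,
and because the elements of $\fH$ absorb $O$ on both sides.
\end{proof}

\begin{lemma}\label{lem:smooth}
For every $u\in V_0+V_1$ there is a non-zero polynomial $h$ such that
$hu\in\bC[z]^m$ and the row $(\widehat{hu})^*$ is $T$-smooth.
\end{lemma}

\begin{proof}
If $h$ works, then so do its multiples. By Lemma \ref{lem:iso} we may
therefore assume that $u\in V_1$. Call a scalar meromorphic function on $\bD$
{\em tame} if its product with some non-zero polynomial is bounded. The tame
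functions form a $\bK$-vector space which contains $\bK$.

By (\ref{eq:Pi}) and (\ref{eq:F}) we can write
\[
\Pi=-\sum_\alpha H_\alpha J\rho_\alpha+\sum_sN_sb_s,
\]
with $N_s\in M_m(\bK)$ and with finitely many linearly independent
$b_s\in\cP$. The functions $\rho_\alpha$ and $b_s$ together satisfy the
hypotheses of Proposition \ref{prop:indep}. Let $f$ be the polynomial which
it provides.

Let $z\in\bD$ be neither a zero of $f$ nor a pole of the coefficients above,
and let $S$ be given by Proposition \ref{prop:bal} for $\Pi(z)$. Every entry
of $S\Pi(z)S^{-1}$ has weak-$L^1$ quasi-norm at most $10m$. Applying
Proposition \ref{prop:indep} to these entries, we find that
\[
\|S\,H_\alpha(z)J\,S^{-1}\|\le\frac{10m^2}{|f(z)|},\qquad\mbox{while}\qquad
\|S\,\bE(\Pi(z))\,S^{-1}\|\le1 .
\]
The matrix $S$ disappears when we take traces:
\[
\bigl|\tr\bigl(H_{\alpha_1}(z)J\cdots H_{\alpha_j}(z)J\;\bE(\Pi(z))\bigr)\bigr|
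\le m\Bigl(\frac{10m^2}{|f(z)|}\Bigr)^j .
\]
Hence $\tr(W\bE(\Pi))$ is tame, for $W$ as in Lemma \ref{lem:trace}. Modulo
$\bK$ we have
\[
u^*\bE(F)u\equiv\sum_\alpha u^*H_\alpha u\;\tau(\rho_\alpha)
=\sum_\alpha\tr(WH_\alpha J)\,\tau(\rho_\alpha)\equiv-\tr(W\bE(\Pi)).
\]
So there is a non-zero polynomial $h$ such that $hu\in\bC[z]^m$ and
$(hu)^*\bE(F)(hu)$ is bounded on $\bD$. By (\ref{eq:cauchy}) the Cauchy
transform of $\sigma_{hu}$ is bounded on $\bD$. By Stieltjes inversion,
$\sigma_{hu}$ has a bounded density.
\end{proof}

\begin{proposition}\label{prop:key}
There exist a non-zero polynomial $f$, an element $\xi\in M_n(\cP\otimes\cP)$
and a $T$-smooth matrix $K\in M_{m\times n}(\cP)$ such that
\begin{equation}\label{eq:key}
\delta(T)f(T)=T\xi-\xi T+w\otimes K .
\end{equation}
\end{proposition}

\begin{proof}
The columns of $(1-O)J$ lie in $V_0$, and those of $J^*O=(1-O)J^*O-J_1$ lie in
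$V_0+V_1$. By Lemmas \ref{lem:iso} and \ref{lem:smooth} there is a non-zero
real polynomial $f$ such that $G=f(1-O)J$ and $G'=fJ^*O$ have polynomial
entries, $\widehat u=0$ for every column $u$ of $G$, and $\widehat u^{\,*}$ is
$T$-smooth for every column $u$ of $G'$. Let $K$ be the matrix formed by the
latter rows. Since $fJ=G+G'^*$, Lemma \ref{lem:lin}.2 gives
\[
\delta(T)f(T)=\sum_{i,j}w_i\otimes w_j^*\,G_{ij}(T)+w\otimes K .
\]
As $\sum_iG_{ij}(T)w_i=0$ for every $j$, the first sum equals
\[
\sum_{i,j}\bigl((w_i\otimes w_j^*)\,G_{ij}(T)-G_{ij}(T)\,(w_i\otimes w_j^*)\bigr).
\]
By telescoping, every expression $\eta T^l-T^l\eta$ has the form
$T\xi-\xi T$. This proves (\ref{eq:key}).
\end{proof}

\section{The singular part, and the application to $\boxplus$}

We now read the identity (\ref{eq:key}) in the two quotient bimodules
$\cP\otimes_{\cA}\cP$ and $\cP\otimes_{\cB}\cP$.

\begin{notation}
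Let $\cF_0=\bC1$. For $l\ge1$ let $\cF_l$ be the span of the reduced words of
length $l$ with letters in $\cA\cup\cB$ whose last letter is in $\cB$. Put
$\cF=\bigoplus_l\cF_l$. Multiplication is a bijection $\cF\otimes\cA\to\cP$, so
$\cP\otimes_{\cA}\cX=\cF\otimes\cX$ for every left $\cA$-module $\cX$. By
freeness, $\bE_A(\cP)=\cA$ and $\bE_A(x^*y)=\tau(x^*y)$ for $x,y\in\cF$. The
same statements hold with the roles of $\cA$ and $\cB$ exchanged.
\end{notation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
$1^o$ For $x\in\cP$, the image of $\delta(x)$ in $\cP\otimes_{\cA}\cP$ is
$1\otimes x-x\otimes1$, and its image in $\cP\otimes_{\cB}\cP$ is $0$. (It
suffices to check this for $x\in\cA\cup\cB$.) With $f,\xi,K$ as in Proposition
\ref{prop:key}, let $\Theta_{\cA}$ be the image of $\xi+1\otimes f(T)$ in
$M_n(\cP\otimes_{\cA}\cP)$, and let $\Theta_{\cB}$ be the image of $-\xi$ in
$M_n(\cP\otimes_{\cB}\cP)$. Then (\ref{eq:key}) becomes
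\begin{equation}\label{eq:theta}
T\Theta_{\cA}-\Theta_{\cA}T=-w\otimes K,\qquad
T\Theta_{\cB}-\Theta_{\cB}T=w\otimes K .
\end{equation}
Write $\Theta_{\cA}=U_{\cA}\otimes C_{\cA}$, where $C_{\cA}$ is a matrix over
$\cP$ and $U_{\cA}$ is a matrix over $\cF$ whose columns are orthonormal in
$L^2(M)^n$. Then $\bE_A(U_{\cA}^*U_{\cA})=1$, and
\[
T_{\cA}:=\bE_A(U_{\cA}^*TU_{\cA})
\]
is a selfadjoint matrix over $\cA$. The map
$x\otimes y\mapsto\bE_A(U_{\cA}^*x)\,y$ is well defined on
$M_n(\cP\otimes_{\cA}\cP)$. Applying it to (\ref{eq:theta}) gives
\[
T_{\cA}C_{\cA}-C_{\cA}T=-\bE_A(U_{\cA}^*w)K,
\]
which is $T$-smooth. Define $U_{\cB},C_{\cB},T_{\cB}$ in the same way from
$\Theta_{\cB}$. The multiplication map $x\otimes y\mapsto xy$ factors through
both quotients, so
\begin{equation}\label{eq:UC}
U_{\cA}C_{\cA}+U_{\cB}C_{\cB}=f(T).
\end{equation}
Thus (\ref{eq:main}) holds with $U=(U_{\cA},U_{\cB})$ and
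$C=\binom{C_{\cA}}{C_{\cB}}$.

$2^o$ Take a Lebesgue null set carrying $\sigma_T^{\,s}$, remove from it the
zeros of $f$, and let $p$ be the corresponding spectral projection of $T$. By
smoothness, $T_0Cp=CpT$. Since $UCp=f(T)p$, the right support of $Cp$ is $p$.
In the polar decomposition $Cp=V|Cp|$ the factor $|Cp|$ commutes with $T$.
Hence $V^*V=p$ and $T_0V=VT$.

It remains to include the eigenspaces at the real zeros $t$ of $f$. For each
such $t$, add a summand $t1_n$ to $T_{\cA}$, add the block $E_T(\{t\})$ to $V$,
and add zero blocks to $U$ and $C$. Then (\ref{eq:main}) still holds, and
$V^*V$ is the singular projection. For every null set $I$ we get
$\sigma_T(I)=\Tr(E_{T_0}(I)VV^*)\le\sigma_{T_0}(I)$.
\end{proof}

The extra fact needed for $\boxplus$ is that induced modules are free over
the algebra generated by the sum.

\begin{lemma}\label{lem:free}
Let $x_1,\ldots,x_k\in\cA$ and $y_1,\ldots,y_k\in\cB$, and put $z_i=x_i+y_i$.
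Suppose that $1,x_1,\ldots,x_k$ are linearly independent, and that so are
$1,y_1,\ldots,y_k$. Let $\cX$ be a left $\cA$-module, and write
$\cP\otimes_{\cA}\cX=\bigoplus_l\cV_l$ with $\cV_l=\cF_l\otimes\cX$. Then there
are sets $\mathcal G_l\subseteq\cV_l$ such that, for every $d\ge0$, the elements
\[
z_{i_1}\cdots z_{i_j}\gamma\qquad(\gamma\in\mathcal G_l,\ j\ge0,\ j+l\le d)
\]
form a basis of $\cV_0\oplus\cdots\oplus\cV_d$.
\end{lemma}

\begin{proof}
For $\eta\in\cV_l$ we have $z_i\eta\in\cV_0\oplus\cdots\oplus\cV_{l+1}$. Its
component in $\cV_{l+1}$ is obtained by prefixing to $\eta$ the letter
$y_i-\tau(y_i)$ if $l$ is even, and the letter $x_i-\tau(x_i)$ if $l$ is odd.
In both cases the $k$ letters are linearly independent. So the map which sends
$(\eta_1,\ldots,\eta_k)\in\cV_l^{\,k}$ to the $\cV_{l+1}$-component of
$\sum_iz_i\eta_i$ is injective. Let $\mathcal G_{l+1}$ be a basis of a
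complement of its image, and let $\mathcal G_0$ be a basis of $\cV_0$. By
induction on $d$, the $\cV_d$-components of the listed elements with $j+l=d$
form a basis of $\cV_d$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Realize $\mu$ and $\nu$ by free selfadjoint tuples $(x_i)$ and $(y_i)$ in a
tracial free product. Let $\cA,\cB$ be the unital algebras they generate, and
let $T=Q(z_1,\ldots,z_k)\in M_n(\cP)$ with $z_i=x_i+y_i$. Then
$\sigma=\sigma_T/n$. Non-degeneracy is exactly the hypothesis of Lemma
\ref{lem:free}. We keep the notations of the preceding proof.

Let $\cX$ be the quotient of $M_{1\times n}(\cP)$ by the subspace of $T$-smooth
rows. It carries commuting actions of $\cP$ on the left and of $T$ on the
right. Let $\theta$ be the image of $\Theta_{\cA}$ in
$(\cP\otimes_{\cA}\cX)^n$. By (\ref{eq:theta}) we have $T\theta=\theta T$.
The right action of $T$ preserves each $\cV_l$. So there is $d$ such that all
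the elements $T^j\theta=\theta T^j$ lie in $(\cV_0\oplus\cdots\oplus\cV_d)^n$.

Use Lemma \ref{lem:free} to write $\theta$ as a finite sum
$\sum_\gamma P_\gamma(z_1,\ldots,z_k)\gamma$, where the $P_\gamma$ are columns
of noncommutative polynomials. By the same lemma, all the columns
$Q^jP_\gamma$ have degree at most $d$. They span a finite-dimensional space,
so there is a non-zero polynomial $g$ with $g(Q)P_\gamma=0$ for all $\gamma$.
Hence $\theta g(T)=g(T)\theta=0$. The columns of $U_{\cA}$ are linearly
independent, so this means that $C_{\cA}\,g(T)$ is $T$-smooth.

By symmetry, after replacing $g$ by a multiple, $C_{\cB}\,g(T)$ is $T$-smooth
too. By (\ref{eq:UC}) the matrix $(fg)(T)$ is $T$-smooth, which says that
$\int_I|fg|^2\,d\sigma_T\le c\,|I|$ for all $I$. A constant multiple of $fg$ is
the required polynomial.
\end{proof}

\section{Small singular values, and the permanence properties}

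Theorem \ref{thm:main} gives no quantitative information at the zeros of $f$.
In this section we study $\sigma_T$ near a single point. The question reduces
to one about the angles between a projection over $A$ and a projection over
$B$. We identify a subspace $D\subseteq\bC^d$ with its orthogonal projection.

\begin{lemma}\label{lem:powers}
Let $p\in M_d(A)$ and $q\in M_d(B)$ be projections. Let $\psi\in M_d(M)$ be such
that $\bE(\psi\psi^*)$ is a projection $D$, and suppose that
$\|\psi-p\psi\|_2$ and $\|\psi-q\psi\|_2$ are at most $\gamma\le1$. Then
\[
\dim D+\|\bE(\psi)\|_2^2\le\Tr p+\Tr q+16d\gamma .
\]
\end{lemma}

\begin{proof}
Let $\Lambda_A$ be the projection of $L^2(M)$ onto the closed span $\mathcal K$
of $1$ and of the reduced words whose first letter is in $B$. Define
$\Lambda_B$ symmetrically, so that $\Lambda_A+\Lambda_B=1+\pvac$. We claim that
$\phi=p\psi$ satisfies
\begin{equation}\label{eq:pow}
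\|\Lambda_A(\phi)\|_2^2\le\|\bE(\phi\phi^*)\|\,\Tr p .
\end{equation}
As a left $A$-module, $L^2(M)=L^2(A)\otimes\mathcal K$. Expand
$\phi=\sum_jW_j\otimes\eta_j$ along an orthonormal basis of $\mathcal K$, chosen
so that the entries of $\Lambda_A(\phi)$ lie in the span of
$\eta_1,\ldots,\eta_l$. The matrix $W=(W_1,\ldots,W_l)$ over $L^2(A)$ satisfies
\[
pW=W,\qquad\bE(WW^*)\le\bE(\phi\phi^*),\qquad\|\bE(W)\|_2=\|\Lambda_A(\phi)\|_2 .
\]
Its right support $s$ has $\Tr s\le\Tr p$. By the Cauchy--Schwarz inequality,
\[
\|\bE(W)\|_2^2=\Tr\bigl(\bE(W)^*Ws\bigr)\le\|\bE(W)^*W\|_2\|s\|_2
\le\|\bE(W)\|_2\,\|\bE(WW^*)\|^{1/2}(\Tr p)^{1/2},
\]
which proves (\ref{eq:pow}).

Now $\|\bE(\phi\phi^*)\|^{1/2}=\sup_{|c|=1}\|c^*\phi\|_2\le1+\gamma$. So
$\|\Lambda_A(\psi)\|_2\le\gamma+(1+\gamma)(\Tr p)^{1/2}$, and
$\|\Lambda_A(\psi)\|_2^2\le\Tr p+8d\gamma$. Add to this the corresponding
inequality for $\Lambda_B$ and $q$.
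\end{proof}

\begin{notation}
For projections $p\in M_d(A)$, $q\in M_d(B)$ and a subspace $D\subseteq\bC^d$ put
\[
h_{p,q}(D)=\Tr(p\wedge D)+\Tr(q\wedge D)-\dim D .
\]
Since $\Tr(p\wedge D)=d-\rk(2-p-D)$, this function of $D$ is upper
semicontinuous, and so attains its maximum. From
$\Tr(p\vee D)+\Tr(p\wedge D)=\Tr p+\dim D$ one gets
\begin{equation}\label{eq:dual}
h_{1-p,1-q}(D^\perp)=h_{p,q}(D)-h_{p,q}(\bC^d).
\end{equation}
\end{notation}

\begin{lemma}\label{lem:stable}
Suppose that $h_{p,q}(\bC^d)\le0$, and that $h_{p,q}(D)<0$ whenever
$0\ne D\ne\bC^d$. Then $e_\eps=1_{[0,\eps^2]}(2-p-q)$ satisfies
$\Tr e_\eps=O(\eps)$. In particular $p\wedge q=0$ and $(2-p-q)^{-1}\in L^{1/4}$.
\end{lemma}

\begin{proof}
We may assume that $e_\eps\ne0$ for all $\eps>0$. Put
$\phi_\eps=e_\eps/\|e_\eps\|_2$ and $\Gamma_\eps=\bE(\phi_\eps\phi_\eps^*)$. Then
$\tr\Gamma_\eps=1$, and both $\|(1-p)\phi_\eps\|_2$ and $\|(1-q)\phi_\eps\|_2$ are
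at most $\eps$.

Let $\Gamma$ be the limit of $\Gamma_\eps$ along some sequence $\eps\to0$, and
let $D\ne0$ be its range. We show that $D=\bC^d$. Put
$\psi_\eps=(D\Gamma_\eps D)^{-1/2}\phi_\eps$, with the inverse taken on $D$ and
extended by zero. Then $\bE(\psi_\eps\psi_\eps^*)=D$ and
$\|\Gamma^{1/2}\psi_\eps-\phi_\eps\|_2\to0$. Hence $\|x\psi_\eps\|_2\to0$, where
\[
x=\Gamma^{1/2}(1-p)\Gamma^{1/2}+1-D\in M_d(A).
\]
For fixed $\lambda>0$, the projection $p_\lambda=1_{[0,\lambda]}(x)$ therefore
satisfies $\|\psi_\eps-p_\lambda\psi_\eps\|_2\to0$. Define $q_\lambda$ likewise.
Lemma \ref{lem:powers} gives $\dim D\le\Tr p_\lambda+\Tr q_\lambda$. The matrix
$\Gamma^{1/2}$ maps $\ker x$ bijectively onto the range of $p\wedge D$. So on
letting $\lambda\to0$ we get $h_{p,q}(D)\ge0$, and thus $D=\bC^d$.

It follows that $\|\Gamma_\eps^{-1/2}\|\le c$ for small $\eps$. Apply Lemma
\ref{lem:powers} to $\psi=\Gamma_\eps^{-1/2}\phi_\eps$ and to the range
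projections of $\Gamma_\eps^{-1/2}p$ and $\Gamma_\eps^{-1/2}q$, with
$\gamma=c\eps$. Here $\bE(\psi)=\bE(e_\eps)^{1/2}$, so the lemma reads
$\Tr e_\eps\le h_{p,q}(\bC^d)+16dc\eps$.
\end{proof}

\begin{notation}
Let $\tM$ be the $*$-algebra of operators affiliated with $M$. Let
$\cS\subseteq\tM$ be either $\bigcup_{r>0}L^r(M)$ or
$\{x:\tau(\log(1+|x|))<\infty\}$. Both are $*$-subalgebras (\cite{FK86},
\cite{HS07}), and both contain $L^{1/4}(M)$.

Call a matrix $x$ over $M$ {\em solvable} if every equation $x\xi=\eta$, with
$\eta$ a column over $\cS$, which has a solution over $\tM$ also has one over
$\cS$. This holds if and only if the partial inverse $x^\dagger$ has entries in
$\cS$. Indeed, in one direction take $\xi=x^\dagger\eta$. In the other, write
the range projection of $x$ as $xy$ with $y$ over $\cS$; then
$x^\dagger=(x^\dagger x)y$. Thus, according to the choice of $\cS$, solvability
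of $x$ is equivalent to property (c) or (d) of Theorem \ref{thm:perm} for
$x^*x$, and also for $x$ itself when $x$ is selfadjoint.
\end{notation}

\begin{proposition}\label{prop:solv}
If all matrices over $\cA$ and over $\cB$ are solvable, then so is every
selfadjoint matrix $T$ over $\cP$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:lin}.1 it suffices to show that $L=L(0)$ is solvable. Put
$L_{\cA}=(1-\chi)L$ and $L_{\cB}=\chi L$. Their kernels in $\tM^m$ are
$K_{\cA}=p\tM^m$ and $K_{\cB}=q\tM^m$, for projections $p\in M_m(A)$ and
$q\in M_m(B)$. We will prove that
\begin{equation}\label{eq:sum}
(K_{\cA}+K_{\cB})\cap\cS^m=(K_{\cA}\cap\cS^m)+(K_{\cB}\cap\cS^m).
\end{equation}
This is enough. Indeed, suppose that $L\xi\in\cS^m$. By hypothesis there are
$\xi_1,\xi_2\in\cS^m$ with $\xi_1-\xi\in K_{\cA}$ and $\xi_2-\xi\in K_{\cB}$. By
(\ref{eq:sum}), $\xi_1-\xi_2=\alpha+\beta$ with $\alpha\in K_{\cA}\cap\cS^m$ and
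$\beta\in K_{\cB}\cap\cS^m$. Then $L(\xi_1-\alpha)=L\xi$.

Among the subspaces at which $h=h_{p,q}$ attains its maximum, choose a maximal
chain. Adjoin $0$ and $\bC^m$ if they are missing, to get
$0=D_0\subsetneq\cdots\subsetneq D_r=\bC^m$. Put $\Delta_j=D_j\ominus D_{j-1}$.
Let $p_j,q_j$ be the range projections of $\Delta_j(p\wedge D_j)$ and
$\Delta_j(q\wedge D_j)$, viewed as matrices of size $\dim\Delta_j$ over $A$ and
$B$. Additivity of the dimension gives
\[
h_{p_j,q_j}(D\ominus D_{j-1})=h(D)-h(D_{j-1}),\qquad
D_{j-1}\subseteq D\subseteq D_j .
\]

We first check the analogue of (\ref{eq:sum}) for the ranges of $p_j$ and
$q_j$. Suppose that $h$ is maximal at $D_{j-1}$, as is always the case for
$j\ge2$. By maximality of the chain, Lemma \ref{lem:stable} applies to
$p_j,q_j$. In particular $p_j\wedge q_j=0$. If $\eta=\alpha+\beta$ is a column
over $\cS$, with $p_j\alpha=\alpha$ and $q_j\beta=\beta$, then
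$\alpha=(2-p_j-q_j)^{-1}(1-q_j)\eta$ is over $\cS$, and hence so is $\beta$. In
the remaining case $j=1$, and $h(D)<h(D_1)$ for all $D\subsetneq D_1$. By
(\ref{eq:dual}), Lemma \ref{lem:stable} applies to $1-p_1,1-q_1$. So
$(p_1+q_1)^{-1}$ has entries in $\cS$, and we can write
$\eta=p_1(p_1+q_1)^{-1}\eta+q_1(p_1+q_1)^{-1}\eta$.

Now let $\eta=\alpha+\beta\in\cS^m$, with $\alpha\in K_{\cA}$ and
$\beta\in K_{\cB}$. We show that $\eta$ belongs to the right-hand side of
(\ref{eq:sum}), by induction on the least $j$ with $D_j\eta=\eta$. The case $j=0$
is trivial, so let $j\ge1$. If $i>j$ and $D_i$ fixes $\alpha$ and $\beta$, then
$\Delta_i\alpha=-\Delta_i\beta$ lies in the range of $p_i\wedge q_i=0$.
Descending from $i=r$, we find that $D_j$ fixes $\alpha$ and $\beta$. By the
preceding paragraph, $\Delta_j\eta=\alpha'+\beta'$, where $\alpha',\beta'$ are
columns over $\cS$ in the ranges of $p_j$ and $q_j$.

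By the definition of $p_j$, the equation $L_{\cA}D_{j-1}\xi=-L_{\cA}\alpha'$ has
a solution over $\tM$. Since $L_{\cA}D_{j-1}$ is a matrix over $\cA$, it has a
solution $\xi$ over $\cS$. Then $\alpha''=\alpha'+D_{j-1}\xi$ belongs to
$K_{\cA}\cap\cS^m$. Define $\beta''\in K_{\cB}\cap\cS^m$ likewise. The column
$\eta-\alpha''-\beta''$ is fixed by $D_{j-1}$, and the induction hypothesis
applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perm}]
Cases (a) and (b) follow from Theorem \ref{thm:main}.2, and cases (c) and (d)
from Proposition \ref{prop:solv}.

Assume (e) for $\cA$ and $\cB$. It implies (b) and (c), which therefore hold over
$\cP$. Let $T\in M_n(\cP)$ be selfadjoint, and take $T_0,U,C,f$ from Theorem
\ref{thm:main}. For a Borel set $I$, let $I_\lambda$ be its open
$\lambda$-neighbourhood. Left multiplication by $T_0$ and right multiplication by
$T$ are commuting selfadjoint operators for $\|\cdot\|_2$. Hence
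\[
\|E_{T_0}(\bR\setminus I_\lambda)\,C\,E_T(I)\|_2
\le\lambda^{-1}\|(T_0C-CT)E_T(I)\|_2 .
\]
Together with (\ref{eq:main}) this gives
\begin{equation}\label{eq:holder}
\int_I|f|^2\,d\sigma_T\le c\,\bigl(\sigma_{T_0}(I_\lambda)+\lambda^{-2}|I|\bigr),
\qquad\lambda>0 .
\end{equation}
Let $Z\subseteq\bR$ be a non-empty finite set which contains the real zeros of
$f$ and the atoms of $\sigma_{T_0}$. Let $\alpha\in(0,1]$ be an exponent which
works in (e) for $T_0$, and in (c) for all $T-t$ with $t\in Z$. Fix
$0<\vartheta\le1/3$.

Consider an interval of length $\eps<1$. The points within distance
$\eps^\vartheta$ of $Z$ carry non-atomic $\sigma_T$-mass
$O(\eps^{\alpha\vartheta})$. On the remaining part $I$ of the interval we have
$|f|\ge c'\eps^{\vartheta\deg f}$. With $\lambda=\eps^{1/3}$ the set $I_\lambda$
misses $Z$ and has diameter at most $3\eps^{1/3}$. So (\ref{eq:holder}) gives
$\sigma_T(I)=O(\eps^{\alpha/3-2\vartheta\deg f})$. For small $\vartheta$ both
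exponents are positive, which proves (e) for $T$.
\end{proof}

\end{document}
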